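\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{thm*}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

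\title{Distinction and multiplicities for arbitrary products of quasi-square-integrable representations of general linear groups over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a quadratic extension $K/F$ of $p$-adic fields, Matringe determined which irreducible products of quasi-square-integrable representations of general linear groups over $K$ are distinguished by the general linear group over $F$. We treat all such products, reducible or not, and in any order. The necessary condition given by Mackey theory is always sufficient. The dimension of the space of invariant linear forms is the rank of the Chow group of an explicit variety, and the cohomology of this variety gives all the higher Ext groups. The same results hold for degenerate principal series. The criterion becomes false when the two kinds of inducing data are mixed.
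\end{abstract}

\section*{Introduction}

Let $K/F$ be a quadratic extension of $p$-adic fields with Galois involution $\sigma$, and put $G_n=GL(n,K)$ and $H_n=GL(n,F)$. A representation $\pi$ of $G_n$ is distinguished if $\Hom_{H_n}(\pi,\C)\neq0$. We write $\pi^*$ for $(\pi^\vee)^\sigma$.

The main theorem of Matringe's paper \cite{M1} concerns a product $\Delta_1\times\dots\times\Delta_t$ of \emph{pairwise unlinked} quasi-square-integrable representations, that is, an irreducible generic representation. It says that the product is distinguished exactly when the $\Delta_i$ can be sorted into pairs $\{\Delta,\Delta^*\}$ and distinguished representations. We remove the hypothesis on the $\Delta_i$, and we also compute the multiplicity, which can now exceed one.

Write $\Delta=[\Delta',\Delta'',\dots]$ when the segment $\Delta$ is cut into consecutive, possibly empty, subsegments such that $\Delta'\otimes\Delta''\otimes\cdots$ is a Jacquet module of $\Delta$.

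\begin{thm*}
Let $\Delta_1,\dots,\Delta_t$ be arbitrary quasi-square-integrable representations. Let $\pi=\Delta_1\times\dots\times\Delta_t$, and let $H$ be the corresponding general linear group over $F$.
\begin{enumerate}
\item The representation $\pi$ is distinguished if and only if one can write $\Delta_i=[\Delta_{i,1},\dots,\Delta_{i,t}]$ for every $i$, with $\Delta_{j,i}=\Delta_{i,j}^*$ for all $i,j$ and with every nonempty $\Delta_{i,i}$ distinguished.
\item Let $Y=Y(\Delta_1,\dots,\Delta_t)$ be the complex variety of Definition \ref{defY}, and let $CH(Y)$ be its total Chow group with complex coefficients. Then
$$\dim\Hom_H(\pi,\C)=\dim CH(Y).$$
\item For every $j\geq0$, one has $\dim\Ext^j_H(\pi,\C)=\sum_m\dim\Gr^W_{2m}H_c^{2m+j}(Y,\C)$, where $W$ is the weight filtration.
\end{enumerate}
The same statements hold if all the $\Delta_i$ are instead the representations attached to segments by Zelevinsky, for instance characters.
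\end{thm*}

The variety $Y$ is defined by explicit matrix equations. In the language of the Langlands correspondence, a point of $Y$ is a Weil--Deligne representation which is a successive extension of the parameters of $\Delta_1,\dots,\Delta_t$, together with a conjugate-orthogonal form on it. For unlinked segments all these extensions split, and one recovers the theorem of \cite{M1}.

The necessity in part 1 is the Mackey computation of \cite{M1}. The converse was known in two situations, in neither of which a segment is really cut. Standard modules were treated by Gurevich \cite{G}; see also \cite{MOY2}. Representations induced from cuspidal ones were treated by Matringe and Offen \cite{MO} and by Matringe, Offen and Yang \cite{MOY1}. Their intertwining periods produce an invariant form from a double coset which normalizes the inducing Levi subgroup. Chaudouard and Chen \cite{CC} study the distinction of induced representations for a generic twist of the inducing data. In our theorem, the double cosets which do not normalize the Levi subgroup count as well.

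One would like Mackey's condition to be sufficient for all irreducible inducing data. We show in Proposition \ref{sharp} that this fails as soon as characters and square-integrable representations are mixed. We do not decide which irreducible subquotients of $\pi$ are distinguished. For unitary and ladder representations, this is done in \cite{M2} and \cite{G}.

To prove the theorem, we compare two modules over an affine Hecke algebra: the $H$-coinvariants of Bernstein's projective generator, and an equivariant homology group. Prasad's conjecture \cite{P} and relative Langlands duality \cite{BSV} suggest that periods should be described by such spaces of parameters. Shtotland \cite{S} has proved an isomorphism of this type for $GL_{2n}/Sp_{2n}$. Our comparison is made in codimension one, a device familiar from geometric representation theory (see for instance \cite{BFN}). It needs only the distinction of products built from blocks with at most four cuspidal factors.

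Section 1 collects notation and known results. In Section 2 we study the varieties. Section 3 contains the comparison of the two modules. The theorem and its consequences are proved in Section 4.

\section{Preliminaries}

\subsection{Notation and Mackey theory}

Representations are smooth and complex, induction and Jacquet functors are normalized, and $\nu=|\det|_K$. For a representation $V$ of $G_n$, let $\Psi(V)$ be its space of $H_n$-coinvariants, and let $\Psi_j(V)=H_j(H_n,V)$ be its smooth homology. The dual of $\Psi_j(V)$ is $\Ext^j_{H_n}(V,\C)$. A projective representation stays projective on every closed subgroup, because it is a direct summand of a sum of representations compactly induced from compact open subgroups.

\begin{prop}\label{mackey}
Let $V$ be a representation of $G_{n_1}\times\dots\times G_{n_t}$. The restriction to $H_n$ of the induced representation has a filtration, functorial in $V$, with one factor $V_s$ for each symmetric matrix $s=(n_{i,j})$ of nonnegative integers with row sums $n_i$. One has
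$$H_\bullet(H_n,V_s)=H_\bullet(L_s,r_sV),$$
where $r_s$ is the Jacquet functor to $\prod G_{n_{i,j}}$, in lexicographic order, and $L_s=\{(g_{i,j}):g_{j,i}=g_{i,j}^\sigma\}$. For $t=2$, the factor with largest $n_{1,2}$ is a subrepresentation and the factor with $n_{1,2}=0$ is a quotient.
\end{prop}

The double cosets, their stabilizers and the modulus characters are computed in \cite{M1}, which gives the formula in degree zero. It follows in all degrees from Shapiro's lemma and the exactness of coinvariants under unipotent groups.

\subsection{Segments}

A \emph{word} is a finite sequence of irreducible cuspidal representations, called its letters. A \emph{line} is a set $\nu^\Z\rho$ of cuspidal representations. We fix a sign $\kappa=\pm1$. A \emph{segment} is a word
$$\Delta=(\rho,\nu^\kappa\rho,\dots,\nu^{(l-1)\kappa}\rho),$$
which we identify with the unique irreducible quotient of the product of its letters in this order. For $\kappa=1$ we get the quasi-square-integrable representations, and for $\kappa=-1$ Zelevinsky's segment representations \cite{Z1}. In both cases, $\Delta=[\Delta_1,\dots,\Delta_t]$ means that the word $\Delta$ is the concatenation of $\Delta_t,\dots,\Delta_1$. A family $(\Delta_{i,j})$ as in part 1 of the theorem is called a \emph{symmetric cutting}.

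For a cuspidal $\rho'$, put $\eps(\rho')=-1$ if $\rho'=\nu^a\rho$ with $2a\in\Z$, where $\rho=\rho^*$ is not distinguished. Put $\eps(\rho')=1$ otherwise. We use the following known facts.

\begin{prop}\label{known}
\begin{enumerate}
\item If $\pi$ is irreducible and distinguished, then $\pi=\pi^*$ and $\dim\Psi(\pi)=1$ \cite{F}.
\item A product of distinguished representations is distinguished. So is $\tau\times\tau^*$ for every irreducible $\tau$ (Flicker, Blanc--Delorme; see \cite[Section 2]{G}).
\item A segment $\Delta=\Delta^*$ with $l$ letters, one of which is $\rho'$, is distinguished if and only if $\eps(\rho')(-\kappa)^{l-1}=1$ (see \cite{M2}).
\end{enumerate}
\end{prop}

\subsection{Hecke algebras}\label{hecke}

Let $\rho$ be a cuspidal representation of $G_d$, and let $G_d^0=\ker\nu$. Let $\Sigma_1$ be compactly induced from an irreducible component of $\rho|_{G_d^0}$. Its endomorphism algebra is $\C[X^{\pm1}]$. We normalize $X$ so that $\Sigma_1/(X-q^z)=\nu^z\rho$, where $q$ is a suitable power of the residual cardinality of $K$.

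A uniformizer of $F$, seen in the center of $H_d$, acts on $\Sigma_1$ by some $cX^m$ with $m\neq0$, and it acts trivially on $\Psi(\Sigma_1)$. Hence
\begin{equation}\label{cusp}
\Psi(\Sigma_1)\text{ is the direct sum of its fibres }\Psi(\nu^z\rho),\text{ and finitely many of them are nonzero.}
\end{equation}

The product $\Sigma_n$ of $n$ copies of $\Sigma_1$ is a projective generator of its Bernstein block. By \cite{He}, its endomorphism algebra is the affine Hecke algebra $\cH_n$ of $GL_n$ with parameter $q$. The generator $X_k$ comes from the $k$-th factor, and the generator $T_k$ from the factors $k$ and $k+1$. We let $\cH_n$ act on the right. Then $V\mapsto\Sigma_n\otimes_{\cH_n}V$ is an equivalence from left modules to the block, and it sends induced modules to products. Moreover,
\begin{equation}\label{tor}
\Psi_j(\Sigma_n\otimes_{\cH_n}V)=\Tor_j^{\cH_n}(\Psi(\Sigma_n),V).
\end{equation}

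Let $I$ be $\Z$ or $\frac12+\Z$, and write $i$ for the letter $\nu^i\rho$. For a multiset $\beta$ of $n$ elements of $I$, let $R_\beta$ be the completion of $\cH_n$ at the corresponding central character. By \cite{BK,R}, in the form given in \cite{W}, it is a completed quiver Hecke algebra of type $A$. In particular it does not depend on $\rho$. It is topologically generated by idempotents $1_\bi$, indexed by the orderings $\bi=(i_1,\dots,i_n)$ of $\beta$, and by elements $x_1,\dots,x_n,\psi_1,\dots,\psi_{n-1}$. These generators are compatible with parabolic subalgebras, and they satisfy
$$X_k1_\bi=q^{i_k}\exp(x_k)1_\bi,\qquad \psi_k1_\bi=1_{s_k\bi}\psi_k,$$
where $s_k=(k,k+1)$. Put $\cO=\C[[x_1,\dots,x_n]]$. The center $Z$ of $R_\beta$ is the ring of $\mathfrak S_n$-invariants of $\bigoplus_\bi\cO1_\bi$. It is regular local of dimension $n$. We need the following standard properties.

\begin{itemize}
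\item[(H1)] There are intertwiners $\varphi_k$ which satisfy the braid relations and $\varphi_kf=s_k(f)\varphi_k$ for $f\in\bigoplus\cO1_\bi$. One has $\varphi_k1_\bi=\psi_k1_\bi$ if $i_k\neq i_{k+1}$. The element $\varphi_k^21_\bi$ is $\pm(x_k-x_{k+1})1_\bi$ if $|i_k-i_{k+1}|=1$, and $1_\bi$ otherwise.
\item[(H2)] The algebra $R_\beta$ is free of rank $n!^2$ over $Z$. At a geometric point where no ratio $X_j/X_l$ equals $q$, the principal series is irreducible \cite{Ka}, so the fibre of $R_\beta$ is a matrix algebra.
\item[(H3)] The quotient of $R_\beta$ by the two-sided ideal generated by $X_1-1$ is a direct factor of the finite Hecke algebra of $\mathfrak S_n$. It is zero unless $\beta$ is the multiset of contents of a Young diagram.
\end{itemize}

A segment corresponds to the one-dimensional module supported on its word, on which all the $x_k$ and $\psi_k$ act by zero.

\begin{LM}\label{support}
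If the cuspidal support of an irreducible representation $\tau$ is not stable under $*$, then $\Psi_j(\tau)=0$ for all $j$.
\end{LM}

\begin{proof}
For cuspidal $\tau$, use the resolution $0\to\Sigma_1\to\Sigma_1\to\tau\to0$ and (\ref{cusp}). Proposition \ref{mackey} then shows that every product of cuspidal representations with the given support has zero homology. Each irreducible representation with this support is a quotient of such a product, so the lemma follows by induction on $j$.
\end{proof}

\section{The varieties $Y_\bi$ and their homology}

\begin{df}\label{defY}
For a word $\bi=(\rho_1,\dots,\rho_n)$, let $Y_\bi$ be the variety of pairs $(N,b)\in M_n(\C)\times GL_n(\C)$ such that:
\begin{itemize}
\item[(Y1)] $N_{j,k}=0$ unless $j<k$ and $\rho_k=\nu^\kappa\rho_j$;
\item[(Y2)] $b_{j,k}=0$ unless $\rho_k=\rho_j^*$, and $b_{k,j}=\eps(\rho_j)b_{j,k}$;
\item[(Y3)] ${}^tNb+\kappa\,bN=0$.
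\end{itemize}
Suppose that $\bi$ is the concatenation of the segments $\Delta_1,\dots,\Delta_t$. Let $J$ be the set of $k$ such that the positions $k$ and $k+1$ lie in the same segment. Then $Y(\Delta_1,\dots,\Delta_t)$ is the subvariety of $Y_\bi$ on which $N_{k,k+1}=1$ for all $k\in J$.
\end{df}

We view $N$ as an endomorphism of $\C^n$, with basis $v_1,\dots,v_n$, and $b$ as a bilinear form. Let $B$ be the group of invertible upper triangular matrices $g$ with $g_{j,k}=0$ unless $\rho_j=\rho_k$. It acts on $Y_\bi$ by change of basis, and it contains the diagonal torus $T$.

For a $T$-variety $U$, we write $CH^T(U)$ for its equivariant Chow group and $\sH(U)$ for its equivariant Borel--Moore homology, both with complex coefficients. They are modules over $H_T^\bullet(\mathrm{pt})=\C[x_1,\dots,x_n]$. We call $U$ \emph{pure} if the cycle map $CH^T(U)\to\sH(U)$ is bijective.

A position $k$ is a \emph{partner of $1$} if $\rho_k=\rho_1^*$, where $k=1$ is allowed only when $\rho_1$ is distinguished. We denote by $\bi(k)$ the word obtained by deleting the positions $1$ and $k$.

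\begin{prop}\label{strat}
The variety $Y_\bi$ is pure, and each of its $B$-orbits contains a point where $b$ is monomial. The module $\sH(Y_\bi)$ has a filtration with one factor
$$\sH(Y_{\bi(k)})[x_1,x_k]/(x_1+x_k)$$
for each partner $k$ of $1$. For $k=1$ this means $\sH(Y_{\bi(1)})$ with $x_1$ acting by zero, and this factor is a quotient.
\end{prop}

\begin{proof}
Let $Y^k$ be the locus where $b_{1,k}$ is the first nonzero entry of the first row of $b$. It is empty unless $k$ is a partner of $1$, and $\bigcup_{l\geq k}Y^l$ is closed.

Suppose $k\geq2$. If $v_k$ is not isotropic, make it so by adding a multiple of $v_1$. Then project the other basis vectors onto the orthogonal of the plane $\langle v_1,v_k\rangle$. This change of basis belongs to $B$, because $b_{1,j}=0$ for $j<k$. It identifies $Y^k$ with the product of a linear representation of $T$ and of the locus where $b_{1,k}$ and $b_{k,1}$ are the only nonzero entries in the rows $1$ and $k$.

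On this locus, $Nv_1=0$ and (Y3) show that the $k$-th row of $N$ vanishes. Deleting the rows and columns $1$ and $k$ gives a point of $Y_{\bi(k)}$. The entries $N_{j,k}$ with $1<j<k$ which are allowed by (Y1) can be chosen freely. Through (Y3) they determine the entries $N_{1,l}$ with $l\neq k$, and these automatically satisfy (Y1). The entry $N_{1,k}$ is free if $\rho_k=\nu^\kappa\rho_1$ and $\eps(\rho_1)=-\kappa$, and it is zero otherwise. Thus
$$Y^k\simeq\mathbb A^m\times\C^\times\times Y_{\bi(k)},$$
where $T$ acts linearly on $\mathbb A^m$ and through $t_1t_k$ on $\C^\times$. The same description holds for $k=1$, by projecting onto $v_1^\perp$.

By induction on $n$, the form $b$ can be made monomial and each $Y^k$ is pure. In particular the $Y^k$ have no odd homology, so the long exact sequences of the stratification break into short ones. This gives the filtration. Comparing with the right exact sequences of Chow groups gives the purity of $Y_\bi$.
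\end{proof}

In the rest of this section, $\bi$ is the concatenation of $\Delta_1,\dots,\Delta_t$, and $Y=Y(\Delta_1,\dots,\Delta_t)$.

\begin{prop}\label{nonempty}
The variety $Y$ is nonempty if and only if $(\Delta_1,\dots,\Delta_t)$ has a symmetric cutting.
\end{prop}

\begin{proof}
Using $T$, we see that $Y\neq\emptyset$ if and only if $Y_\bi$ has a point with $N_{k,k+1}\neq0$ for all $k\in J$. This condition is $B$-invariant, so we may take $b$ monomial. Its permutation can be any involution $w$ such that $\rho_{w(k)}=\rho_k^*$ for all $k$, and $\eps(\rho_k)=1$ at the fixed points.

For such $b$, condition (Y3) says that $N_{j,k}$ is a prescribed nonzero multiple of $N_{w(k),w(j)}$. When these two entries coincide, that is when $k=w(j)$, it imposes nothing if $\eps(\rho_j)=-\kappa$, and it forces the entry to vanish otherwise. So a suitable $N$ exists exactly when:
\begin{itemize}
\item $w$ is decreasing on each segment;
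\item $\eps(\rho_k)=-\kappa$ whenever $k\in J$ and $w(k)=k+1$.
\end{itemize}
Given such a $w$, let $\Delta_{i,j}$ be the part of $\Delta_i$ which $w$ sends into $\Delta_j$. Then $\Delta_i=[\Delta_{i,1},\dots,\Delta_{i,t}]$ and $\Delta_{j,i}=\Delta_{i,j}^*$. The involution $w$ reverses $\Delta_{i,i}$, and the sign condition at the middle of $\Delta_{i,i}$ is that of Proposition \ref{known}(3). Conversely, a symmetric cutting defines such a $w$, which maps $\Delta_{i,j}$ onto $\Delta_{j,i}$ in reverse order.
\end{proof}

We now compute the homology of $Y$. For $k\in J$, put $f_k=N_{k,k+1}$. For each of the $t$ positions $k\notin J$, take an affine line with coordinate $f_k$, on which $T$ acts by $t_k$. Let $U=Y_\bi\times\mathbb A^t$. For $S\subset\{1,\dots,n\}$, let $U_S\subset U$ be the common zero set of the $f_k$ with $k\in S$.

Let $\bi_S$ be the word obtained by cutting each segment after the positions in $S\cap J$ and reversing the order of its pieces. After renumbering the basis, $U_S$ is the product of $Y_{\bi_S}$ and an affine space, so it is pure. The alternating sums of direct images make
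$$C_j=\bigoplus_{|S|=j}\sH(U_S)$$
into a complex.

\begin{prop}\label{cube}
One has $H_0(C_\bullet)\simeq CH(Y)$ and $\dim H_j(C_\bullet)=\sum_m\dim\Gr^W_{2m}H_c^{2m+j}(Y,\C)$.
\end{prop}

\begin{proof}
The weights of $f_1,\dots,f_n$ form a basis of the character lattice of $T$. So the open set $U^\circ$ where no $f_k$ vanishes is $T\times Y$. Its equivariant Chow group and homology are the ordinary Chow group and Borel--Moore homology of $Y$, up to an even shift and the matching Tate twist. The first assertion is then the localization sequence for Chow groups.

The closed subsets $U_S$ give a spectral sequence of mixed Hodge structures
$$E^1_{j,a}=\bigoplus_{|S|=j}\sH_a(U_S)\ \Longrightarrow\ \sH_{a+j}(U^\circ).$$
By purity, $E^1_{j,a}$ vanishes for odd $a$ and has weight $-a$ for even $a$. So the sequence degenerates at $E^2$, and $E^2_{j,2m}=\Gr^W_{-2m}\sH_{2m+j}(U^\circ)$. Borel--Moore homology is dual to cohomology with compact support, which gives the second assertion.
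\end{proof}

\section{Structure of the coinvariants of $\Sigma_n$}

In this section $\rho=\rho^*$ and $\eps=\eps(\rho)$. All letters lie in $I$, so that $i^*=-i$.

\subsection{Two families of modules}

For a right $R_\beta$-module $M_\beta$, we put $M_\bi=M_\beta1_\bi$.

\begin{df}
A \emph{Mackey family} is a family of finitely generated right $R_\beta$-modules $M_\beta$, with $M_\emptyset=\C$, such that:
\begin{enumerate}
\item the $\cO$-module $M_\bi$ has a filtration with one factor $M_{\bi(k)}[[x_1,x_k]]/(x_1+x_k)$ for each partner $k$ of $1$;
\item the factor with $k=1$, if present, is a quotient, and the projections onto these quotients commute with $\psi_2,\dots,\psi_{n-1}$.
\end{enumerate}
\end{df}

Let $M^{\rm per}_\beta$ be the completion of $\Psi(\Sigma_n)$ at $\beta$. Let $M^{\rm geo}_\beta$ be the completion of $\bigoplus_\bi\sH(Y_\bi)$, where $\bi$ runs over the orderings of $\beta$.

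The second one is an $R_\beta$-module in the following way. Let $E$ be the space of representations of dimension $\beta$ of the quiver with arrows $i\to i-\kappa$, and let $\mathsf G$ be the group of graded automorphisms acting on it. Let $\widetilde E\to E$ be the variety of representations with a stable complete graded flag. By \cite{VV,R}, the quiver Hecke algebra is the convolution algebra given by the $\mathsf G$-equivariant Borel--Moore homology of $\widetilde E\times_E\widetilde E$. The two orientations give the same algebra, after changing the signs of some $\psi_k1_\bi$. Let $\mathcal X\to E$ be the smooth variety of pairs $(N,b)$ with $N\in E$ satisfying (Y2) and (Y3). The convolution algebra acts on the equivariant homology of $\mathcal X\times_E\widetilde E$, which is $\bigoplus_\bi\sH(Y_\bi)$.

If $|i_k-i_{k+1}|>1$, exchanging $v_k$ and $v_{k+1}$ identifies $Y_{s_k\bi}$ with $Y_\bi$, and $\psi_k$ acts by this identification. If $i_{k+1}=i_k+\kappa$, the exchange identifies $Y_{s_k\bi}$ with the closed subset $N_{k,k+1}=0$ of $Y_\bi$, and $\psi_k:\sH(Y_{s_k\bi})\to\sH(Y_\bi)$ is the direct image, up to sign.

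\begin{prop}\label{families}
Both $(M^{\rm per}_\beta)$ and $(M^{\rm geo}_\beta)$ are Mackey families.
\end{prop}

\begin{proof}
For $M^{\rm geo}$, the first condition is Proposition \ref{strat}. The projection in the second condition is restriction to the open set $Y^1$, followed by passage to $\C^n/\C v_1\simeq v_1^\perp$. It commutes with $\psi_2,\dots,\psi_{n-1}$, because the correspondences defining these operators only move the flag in $\C^n/\C v_1$.

For $M^{\rm per}$, the case $n=1$ follows from (\ref{cusp}) and Proposition \ref{known}(1). For $n\geq2$, apply Proposition \ref{mackey} to $\Sigma_1\times\Sigma_{n-1}$. The factors with $0<n_{1,2}<d$ have no homology, since $\Sigma_1$ is cuspidal. The factor with $n_{1,2}=0$ has no higher homology, since $\Sigma_1\otimes\Sigma_{n-1}$ is projective. We get an exact sequence of $\cH_1\otimes\cH_{n-1}$-modules
$$0\to(\Sigma_1\otimes r\Sigma_{n-1})_{G_d\times H_{(n-2)d}}\to\Psi(\Sigma_n)\to\Psi(\Sigma_1)\otimes\Psi(\Sigma_{n-1})\to0,$$
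where $r$ is the Jacquet functor to $G_d\times G_{(n-2)d}$. The last term gives the factor with $k=1$.

By the geometric lemma, $r\Sigma_{n-1}$ is filtered by copies of the projective representation $\Sigma_1\otimes\Sigma_{n-2}$, one for each position $k\geq2$. So the first term is filtered by the modules $(\Sigma_1\otimes\Sigma_1^\sigma)_{G_d}\otimes\Psi(\Sigma_{n-2})$. The space $(\Sigma_1\otimes\Sigma_1^\sigma)_{G_d}$ is the multiplicity space of an irreducible representation of $G_d^0$ in $\Sigma_1^\sigma$, so it is free of rank one over $\C[X_k^{\pm1}]$. On its fibre at $X_k=q^z$, the element $X_1$ acts by $q^{-z}$, because $(\nu^z\rho)^*=\nu^{-z}\rho$. Hence it is $\C[X_1^{\pm1},X_k^{\pm1}]/(X_1X_k-1)$.

By induction all these modules are finitely generated, so we may complete.
\end{proof}

\subsection{Reflexivity}

An involution $w$ is \emph{admissible} for $\bi$ if $i_{w(k)}=-i_k$ for all $k$, and if it has no fixed point when $\eps=-1$. Put
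$$\cO_w=\cO/(x_k+x_{w(k)}:1\leq k\leq n).$$
In a Mackey family, $M_\bi$ has a filtration whose factors are the $\cO_w$ with $w$ admissible, each occurring once. We assume that admissible involutions exist, since otherwise $M_\beta=0$.

Call $(\bi,w)$ \emph{maximal} if $w$ has at most one fixed point. Then $\cO_w$ has dimension $r=\lfloor n/2\rfloor$. The maximal pairs form a single $\mathfrak S_n$-orbit, so the image $A$ of $Z$ in $\cO_w$ is the same quotient of $Z$ for all of them. It is the ring of invariants of a product of symmetric groups and one hyperoctahedral group, so it is regular local of dimension $r$.

Above the generic point of $A$, the $x_k$ are pairwise distinct. So the fibre of $\coprod_\bi\Spec\cO\to\Spec Z$ over this point is reduced of length $n!$. It consists of the generic points of the maximal $\cO_w$.

\begin{prop}\label{reflexive}
In a Mackey family, $M_\beta$ is a torsion-free $A$-module of rank $n!$. It is reflexive, except possibly when $I=\Z$, $\eps=1$ and $n$ is even.
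\end{prop}

\begin{proof}
Put $s=1$ in the excepted case and $s=2$ otherwise. For a finitely generated $Z$-module $M$, put $K^p(M)=\Ext_Z^{n-p}(M,Z)$. For an $\cO$-module this is also $\Ext_\cO^{n-p}(M,\cO)$. We claim that
\begin{equation}\label{deficiency}
\dim K^p(M_\beta)\leq p-s\qquad\text{for all }p<r,
\end{equation}
where a module of negative dimension is zero.

If fixed points cannot occur, all the $\cO_w$ have dimension $r$. Then $M_\beta$ is Cohen--Macaulay and the claim holds. Assume now that $I=\Z$ and $\eps=1$, and argue by induction on $n$.

Let $M'_\bi\subset M_\bi$ be the submodule made of the factors with $k\geq2$. Applying $K^p$ to such a factor gives a power series module in one variable over $K^{p-1}(M_{\bi(k)})$. By induction, $M'_\bi$ therefore satisfies (\ref{deficiency}). The element $y=X_1-1$ kills $M_\bi/M'_\bi$. The exact sequence
$$K^p(M_\bi/M'_\bi)\to K^p(M_\bi)\to K^p(M'_\bi)$$
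then shows that $\dim yK^p(M_\beta)\leq p-s$. Now $K^p(M_\beta)$ is a left $R_\beta$-module, and $R_\beta$ is finite over $Z$. So the submodule $R_\beta yK^p(M_\beta)$ satisfies the same bound. By (H3), the quotient by this submodule has finite length. This proves (\ref{deficiency}) if $p\geq s$, and also if $\beta$ is not the multiset of contents of a Young diagram.

In the remaining case, let $m\geq1$ be the multiplicity of $0$ in $\beta$. Then $n\geq m^2$ and $n\equiv m\pmod2$. Every $\cO_w$ has depth at least $(n-m)/2$, hence so has $M_\beta$. This number equals $r$ if $m=1$, and it is at least $m(m-1)/2\geq s$ if $m\geq2$. Thus $K^p(M_\beta)=0$ for $p<\min(r,s)$, and the claim is proved.

By local duality, (\ref{deficiency}) implies that $M_\beta$ has depth at least $\min(s,r-c)$ at each prime of dimension $c$. So its only associated prime is the generic point of $A$, and $M_\beta$ embeds in its localization at that point. This localization is $\bigoplus\Frac\cO_w$, taken over the maximal pairs. Hence $M_\beta$ is a torsion-free $A$-module of rank $n!$. If $s=2$, it satisfies Serre's condition $(S_2)$, so it is reflexive.
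\end{proof}

\subsection{Comparison in codimension one}

Consider a maximal pair $(\bi,w)$ and a position $k$ of one of the following kinds. The word $\bi$ begins with the block
\begin{itemize}
\item[(a)] $(i,j,-j,-i)$, where $|i-j|=1$, and $k\in\{1,3\}$; or
\item[(b)] $(i,0,-i)$, where $i=\pm1$, and $k\in\{1,2\}$; or
\item[(c)] $(\eps/2,-\eps/2)$, and $k=1$.
\end{itemize}
The involution $w$ reverses this block. The other letters form consecutive pairs exchanged by $w$, possibly followed by a fixed letter $0$.

Let $\fs$ be the linear space defined by the equations $x_j+x_{w(j)}=0$ and $x_k=x_{k+1}$. In each case the $n$ pairs $(i_j,x_j|_\fs)$ are pairwise distinct.

\begin{LM}\label{walls}
For $M=M^{\rm per}$ and for $M=M^{\rm geo}$, the support of the $\cO$-module $M_\bi/M_{s_k\bi}\psi_k$ contains the generic point of $\fs$.
\end{LM}

\begin{proof}
Let $T_\fs$ be the subtorus of $(\C^\times)^n$ with Lie algebra $\fs$.

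Take first $M=M^{\rm per}$. For $z\in\fs$, consider the product of the $\nu^{i_j+z_j}\rho$. We form a quotient $\pi_z$ of it by modifying the first block. In case (a), we replace each half of the block by its irreducible quotient, which gives a product $\tau\times\tau^*$. In cases (b) and (c), we replace the whole block by its irreducible quotient. By Proposition \ref{known}, used for both signs $\kappa$, every $\pi_z$ is distinguished.

The $\pi_z$ are the fibres of a quotient $\Pi$ of $\Sigma_n$, defined over a translate of $T_\fs$. The finitely generated module $\Psi(\Pi)$ has all its fibres nonzero, so its support is this whole translate. In the completed Hecke module of $\Pi$, the element $\psi_k$ kills the generator, since the irreducible quotients above are supported on a single word. So the completion of $\Psi(\Pi)$ at $\bi$ is a quotient of $M_\bi/M_{s_k\bi}\psi_k$. This proves the lemma for $M^{\rm per}$.

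Take now $M=M^{\rm geo}$. For a $T$-variety $V$, one has $CH^T(V)\otimes_{\C[x]}\C[\fs]=CH^{T_\fs}(V)$. By the localization theorem, this module is generically nonzero exactly when $T_\fs$ has a fixed point in $V$; see \cite[Section 2]{Br}. At a point fixed by $T_\fs$, the form $b$ is monomial with permutation $w$, because the pairs $(i_j,x_j|_\fs)$ are distinct.

Suppose that $i_{k+1}=i_k+\kappa$. By purity, our module is the completion of $CH^T(V)$, where $V\subset Y_\bi$ is given by $N_{k,k+1}\neq0$. We have $w(k+1)<w(k)$, and $\eps=-\kappa$ in case (c). As in the proof of Proposition \ref{nonempty}, $V$ has a point where $b$ is monomial with permutation $w$, and where $N$ is supported on the entries $(k,k+1)$ and $(w(k+1),w(k))$. This point is fixed by $T_\fs$, as required.

Suppose that $i_{k+1}=i_k-\kappa$. Then $M_{s_k\bi}/M_\bi\psi_k$ is the completion of $CH^T(V')$, where $V'\subset Y_{s_k\bi}$ is given by $N_{k,k+1}\neq0$. At a point of $V'$ fixed by $s_k(T_\fs)$, the form $b$ would be monomial with permutation $w'=s_kws_k$. In cases (a) and (b) we have $w'(k+1)>w'(k)$, and in case (c) we have $\eps=\kappa$. So (Y1) and (Y3) would force $N_{k,k+1}=0$, and there is no such point. Hence $M_\bi\psi_k=M_{s_k\bi}$ at the generic point of $s_k(\fs)$. At the generic point of $\fs$ we get
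$$M_{s_k\bi}\psi_k=M_\bi\psi_k^2=(x_k-x_{k+1})M_\bi.$$
This is a proper submodule by Nakayama's lemma, since $M_\bi$ has the factor $\cO_w$.
\end{proof}

\begin{thm}\label{compare}
For every $\beta$, the $R_\beta$-modules $M_\beta^{\rm per}$ and $M_\beta^{\rm geo}$ are isomorphic.
\end{thm}

\begin{proof}
Write $M$ and $M'$ for the two modules. Assume first that we are not in the excepted case of Proposition \ref{reflexive}.

By (H2), the algebra $R_\beta\otimes_Z\Frac A$ is central simple of degree $n!$. So the generic fibres of $M$ and $M'$ are isomorphic simple modules, and we identify them. We will show that for each prime $\fp$ of height one in $A$, the lattice $M'_\fp$ equals $\fp^aM_\fp$ for some $a\in\Z$. Since $A$ is factorial and both modules are reflexive, this gives $M'=fM$ for some $f\in\Frac A$.

If no ratio $X_j/X_l$ equals $q$ above $\fp$, then $R_\beta\otimes_ZA_\fp$ is an Azumaya algebra by (H2), and all its lattices in the simple module are proportional.

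Otherwise, a point above $\fp$ is the generic point of a hyperplane $x_j=x_l$ in a maximal $\Spec\cO_w$, with $|i_j-i_l|=1$. There are three possibilities: $j$ and $l$ lie in different transpositions of $w$, or one of them is fixed by $w$, or $l=w(j)$. After permuting the positions, the point is the generic point of $\fs$ in case (a), (b) or (c) respectively. In particular the $X_j$ are pairwise distinct there, so $\coprod_\bi\Spec\cO\to\Spec Z$ is \'etale above $\fp$.

Extend scalars to the strict henselization of $A_\fp$. Both lattices become direct sums of rank one weight modules $M_\chi$ and $M'_\chi$, indexed by the $n!$ orderings $\chi$ of the eigenvalues of the $X_j$. Write $M'_\chi=\fp^{a(\chi)}M_\chi$. We must show that the function $a$ is constant.

Call two eigenvalues linked if their ratio is $q^{\pm1}$ modulo $\fp$. If the eigenvalues in positions $k$ and $k+1$ are not linked, then $\varphi_k$ is invertible there by (H1), so $a(s_k\chi)=a(\chi)$. It follows that $a(\chi)$ depends only on the relative order inside each linked pair. There are two linked pairs in cases (a) and (b), and one in case (c).

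Let $\chi$ and $k$ be as in Lemma \ref{walls}. On $M_\chi$, the operator $\psi_k^2$ is a uniformizer. So the lemma gives
$$M_{s_k\chi}\psi_k=\fp M_\chi\qquad\text{and}\qquad M'_{s_k\chi}\psi_k=\fp M'_\chi,$$
and therefore $a(s_k\chi)=a(\chi)$. This settles case (c). In cases (a) and (b), the four possible relative orders are the vertices of a square. The blocks $(i,j,-j,-i)$ and $(j,i,-i,-j)$, respectively $(1,0,-1)$ and $(-1,0,1)$, give two opposite vertices. The two values of $k$ give the two edges at each of them. So $a$ is constant in these cases too.

It remains to treat $I=\Z$, $\eps=1$ and $n$ even. Let $\beta^+$ be $\beta$ with one more letter $0$. In a Mackey family, $M_\beta$ is a quotient of the $R_\beta$-module $\bigoplus_\bi M_{(0,\bi)}\subset M_{\beta^+}$. By Proposition \ref{reflexive}, $M_\beta$ embeds in its generic fibre. So the kernel consists of the elements which vanish at the generic points of the maximal $\cO_w$ with $w(1)=1$. This description is preserved by the isomorphism already obtained for $\beta^+$, which therefore induces one for $\beta$.
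\end{proof}

\section{Distinguished products and their multiplicities}

\begin{thm}\label{main}
Let $\kappa=\pm1$, and let $\Delta_1,\dots,\Delta_t$ be arbitrary segments. Put $\pi=\Delta_1\times\dots\times\Delta_t$ and $Y=Y(\Delta_1,\dots,\Delta_t)$, and let $H$ be the corresponding general linear group over $F$.
\begin{enumerate}
\item The representation $\pi$ is distinguished if and only if $(\Delta_1,\dots,\Delta_t)$ has a symmetric cutting.
\item One has $\dim\Hom_H(\pi,\C)=\dim CH(Y)$.
\item For all $j\geq0$, one has $\dim\Ext_H^j(\pi,\C)=\sum_m\dim\Gr^W_{2m}H_c^{2m+j}(Y,\C)$.
\end{enumerate}
\end{thm}

Before the proof, we describe the two extreme orders. Call a multiset of segments \emph{orthogonal} if it can be sorted into pairs $\{\Delta,\Delta^*\}$ and distinguished segments. The exponent of $\Delta$ is the real number $a$ such that $\nu^{-a}\Delta$ is unitary. The first part below contains the theorem of \cite{M1} and its known extension to standard modules.

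\begin{cor}
Let $\kappa=1$ and $\mathfrak m=\{\Delta_1,\dots,\Delta_t\}$.
\begin{enumerate}
\item If the exponents of the $\Delta_i$ are nonincreasing, then $\dim\Hom_H(\pi,\C)$ is $1$ when $\mathfrak m$ is orthogonal, and $0$ otherwise.
\item If they are nondecreasing, then $\pi$ is distinguished if and only if $\mathfrak m$ can be made orthogonal by repeatedly replacing two linked segments by their union and intersection.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\mathbb A$ be the affine space of matrices $N$ satisfying (Y1) and $N_{k,k+1}=1$ for $k\in J$. Let $N_0$ be its block diagonal point. Each $N\in\mathbb A$ is a representation of a union of equioriented quivers of type $A$, so it defines a multiset of segments. By the Krull--Schmidt theorem for forms (see \cite{DW}), $N$ admits a form $b$ if and only if this multiset is orthogonal.

In the first case all the extensions above the diagonal split, so $\mathbb A$ is a single orbit of the block unipotent group. Then $Y$ is open in a vector bundle over $\mathbb A$. Hence $CH(Y)=\C$ if $N_0$ admits a form, and $Y$ is empty otherwise.

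In the second case all the nonzero extension groups occur above the diagonal. So $\mathbb A$ is transversal to the orbit of $N_0$, and it is contracted onto $N_0$ by conjugation. It therefore meets exactly the orbits whose closure contains $N_0$. By \cite{Z2}, these are obtained by the stated operations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{cube}, part 2 is the case $j=0$ of part 3. The Chow group of a nonempty variety is nonzero, so part 1 follows from part 2 and Proposition \ref{nonempty}. It remains to prove part 3.

\emph{Reduction to one line.} Segments on different lines commute, so $\pi$ is a product of representations $\pi_L$ supported on distinct lines $L$. Apply Proposition \ref{mackey} to this product. A factor has zero homology unless $n_{L,L'}=0$ whenever $L'\neq L^*$. For $L=L'$ this follows from Lemma \ref{support}. For $L\neq L'$ it follows from the vanishing of Ext between representations with different cuspidal supports. At most one factor remains, and
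$$\Ext_H^\bullet(\pi,\C)\simeq\bigotimes_{L=L^*}\Ext^\bullet_H(\pi_L,\C)\otimes\bigotimes_{\{L,L^*\},\ L\neq L^*}\Ext_G^\bullet(\pi_L,(\pi_{L^*})^*).$$
Here the groups have the appropriate sizes, and a term of the second kind is zero if the two sizes differ. The variety $Y$ is the product of the corresponding varieties. By the K\"unneth formula, we may treat each term separately.

By Section \ref{hecke}, a term of the second kind depends only on the relative positions of the segments in $L$. We may therefore move the segments on $L$ to the half-line $\{\nu^i:i\geq1\}$ of characters of $K^\times$, and those on $L^*$ to the dual half-line. This does not change the variety. The argument just given, applied to the two half-lines, shows that the term equals $\Ext_H^\bullet(\pi',\C)$ for the new product $\pi'$. So we may assume that all letters lie on one line $L=L^*$. Such a line is $\{\nu^i\rho:i\in I\}$ with $\rho=\rho^*$, as in Section 3.

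\emph{A projective resolution.} Let $V$ be the $R_\beta$-module of $\pi$. With the notation of Proposition \ref{cube}, put $P_j=\bigoplus_{|S|=j}R_\beta1_{\bi_S}$. We label the variables by the original positions of the letters in $\bi$. For $k\notin S$, define a map from the term $S\cup\{k\}$ to the term $S$ as follows.
\begin{itemize}
\item If $k\notin J$, it is right multiplication by $x_k$.
\item If $k\in J$, it is right multiplication by the product of $\psi$'s which reorders $\bi_S$ into $\bi_{S\cup\{k\}}$ inside the segment containing $k$. This product crosses exactly one pair of letters which differ by $1$.
\end{itemize}
The letters of a segment are distinct, so these maps commute by (H1). With alternating signs they form a complex.

This complex is a resolution of $V$. Since induction is exact, it suffices to check this for a single segment. Then $1_\bj R_\beta1_{\bi_S}$ is free of rank one over $\cO$ for every ordering $\bj$. By (H1), $1_\bj P_\bullet$ is a Koszul complex on $n$ elements. The last element is $x_n$. For $k<n$, the $k$-th element is $\pm(x_k-x_{k+1})$ if the letters $i_k$ and $i_{k+1}$ occur in this order in $\bj$, and a unit otherwise. So $1_\bj P_\bullet$ is acyclic for $\bj\neq\bi$, and it resolves $\C$ for $\bj=\bi$, as required.

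\emph{Conclusion.} By (\ref{tor}), the flatness of completion and Theorem \ref{compare},
$$\Psi_j(\pi)=H_j(M^{\rm per}_\beta\otimes_{R_\beta}P_\bullet)\simeq H_j(M_\beta^{\rm geo}\otimes_{R_\beta}P_\bullet).$$
On $M^{\rm geo}_\beta$, the maps defined above act, up to signs depending only on $k$, as the direct images along $U_{S\cup\{k\}}\subset U_S$. For $k\notin J$, this is the fact that the direct image along a zero section is multiplication by the Euler class. So the last complex is the completion of $C_\bullet$, and part 3 follows from Proposition \ref{cube}.
\end{proof}

\begin{rem}
The multiplicity is at least the number of irreducible components of $Y$. By Proposition \ref{mackey}, it is at most the number of symmetric cuttings, but it need not be equal to it. For example, let $\rho=\rho^*$ be cuspidal, take $\kappa=1$, and let
$$\pi=\nu^{1/2}\rho\times\nu^{-1/2}\rho\times\nu^{1/2}\rho\times\nu^{-1/2}\rho.$$
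There are two symmetric cuttings. If $\rho$ is distinguished, then $Y=GL_2(\C)$ and the multiplicity is $1$. If it is not, then $Y=\{(a,g)\in\C\times GL_2(\C):ag_{1,1}=0\}$ has two components and the multiplicity is $2$.
\end{rem}

Finally, part 1 of the theorem does not extend to arbitrary inducing data, even unitary ones.

\begin{prop}\label{sharp}
Let $\mathbf 1_2$ and $\mathrm{St}_2$ be the trivial and Steinberg representations of $G_2$. The representation $\mathbf 1_2\times\mathrm{St}_2\times\mathbf 1_2$ of $G_6$ is not distinguished, although one of its factors $V_s$ in Proposition \ref{mackey} has a nonzero invariant linear form.
\end{prop}

\begin{proof}
Take $n_{i,j}=1$ for $i\neq j$ and $n_{i,i}=0$. The Jacquet module is a character whose components in the positions $(1,2),(1,3),(2,1),(2,3),(3,1),(3,2)$ are
$$\nu^{-1/2},\quad\nu^{1/2},\quad\nu^{1/2},\quad\nu^{-1/2},\quad\nu^{-1/2},\quad\nu^{1/2}.$$
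This character is trivial on $L_s$, so $V_s$ has a nonzero invariant form. On the other hand, the product is irreducible and unitary. By the main theorem of \cite{M2}, every Speh factor which occurs with odd multiplicity in a distinguished irreducible unitary representation is itself distinguished. Here $\mathrm{St}_2$ occurs once, and it is not distinguished by Proposition \ref{known}(3).
\end{proof}

\begin{thebibliography}{MOY2}
\bibitem[BSV]{BSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[Br]{Br} M. Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups 2 (1997).
\bibitem[BK]{BK} J. Brundan and A. Kleshchev, \emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. 178 (2009).
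\bibitem[CC]{CC} P.-H. Chaudouard and C. Chen, \emph{Generic distinction of induced representations: the case of symmetric spaces}, arXiv:2610.27458.
\bibitem[DW]{DW} H. Derksen and J. Weyman, \emph{Generalized quivers associated to reductive groups}, Colloq. Math. 94 (2002).
\bibitem[F]{F} Y. Flicker, \emph{On distinguished representations}, J. Reine Angew. Math. 418 (1991).
\bibitem[G]{G} M. Gurevich, \emph{On a local conjecture of Jacquet, ladder representations and standard modules}, Math. Z. 281 (2015).
\bibitem[He]{He} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).
\bibitem[Ka]{Ka} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem[M1]{M1} N. Matringe, \emph{Distinction and Asai $L$-functions for generic representations of general linear groups over $p$-adic fields}, arXiv preprint (2009); published as \emph{Distinguished generic representations of $GL(n)$ over $p$-adic fields}, Int. Math. Res. Not. (2011).
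\bibitem[M2]{M2} N. Matringe, \emph{Unitary representations of $GL(n,K)$ distinguished by a Galois involution for a $p$-adic field $K$}, Pacific J. Math. 271 (2014).
\bibitem[MO]{MO} N. Matringe and O. Offen, \emph{Intertwining periods and distinction for $p$-adic Galois symmetric pairs}, Proc. Lond. Math. Soc. 125 (2022).
\bibitem[MOY1]{MOY1} N. Matringe, O. Offen and C. Yang, \emph{On local intertwining periods}, J. Funct. Anal. 286 (2024).
\bibitem[MOY2]{MOY2} N. Matringe, O. Offen and C. Yang, \emph{Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations}, arXiv:2509.00441.
\bibitem[P]{P} D. Prasad, \emph{A `relative' local Langlands correspondence}, arXiv:1512.04347.
\bibitem[R]{R} R. Rouquier, \emph{Quiver Hecke algebras and 2-Lie algebras}, Algebra Colloq. 19 (2012).
\bibitem[S]{S} G. Shtotland, \emph{Relative Kazhdan--Lusztig isomorphism for $GL_{2n}/Sp_{2n}$}, arXiv:2601.22846.
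\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. 659 (2011).
\bibitem[W]{W} B. Webster, \emph{On graded presentations of Hecke algebras and their generalizations}, Algebr. Comb. 3 (2020).
\bibitem[Z1]{Z1} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).
\bibitem[Z2]{Z2} A. Zelevinsky, \emph{The $p$-adic analogue of the Kazhdan--Lusztig conjecture}, Funct. Anal. Appl. 15 (1981).
\end{thebibliography}

\end{document}
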